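\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\PSH}{PSH}
\def\dc{\mathrm{dd^c}}
\def\C{\mathbb{C}}
\def\B{\mathbb{B}}
\def\e{\varepsilon}

\begin{document}
\title{Pluripolar hulls of analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pluripolar hull of an analytic curve, in a Stein manifold or in any compact complex manifold, coincides with its maximal fine analytic continuation. This settles a problem that goes back to Edlund and J\"oricke. The proof combines a gluing of quasi-plurisubharmonic functions, similar to that used by Collins--Tosatti and Dang to identify null loci, with a determinant inequality. As an application, the graph of a holomorphic function of one variable is complete pluripolar if and only if the function has no fine analytic continuation. We also show that the hull of a graph has countable fibres, and that lying in the hull is a symmetric relation between curves.
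\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A plurisubharmonic function which equals $-\infty$ on a given set may be forced to equal $-\infty$ at other points. All such points form the \emph{pluripolar hull} of the set \cite{Zer89,LP99}. The hull of a piece of analytic curve contains its analytic continuations. Levenberg, Martin and Poletsky \cite{LMP92} conjectured that the graph of a holomorphic function over its domain of existence is complete pluripolar, so that its hull contains nothing more. Edigarian and Wiegerinck \cite{EW03} disproved this, and hulls with several sheets were later found in \cite{Zwo05,PW06}.

Edlund and J\"oricke \cite{EJ06} explained the examples known to them by continuation in the sense of Fuglede's finely holomorphic functions. They proved that fine analytic continuation of a function on the disc enlarges the hull of its graph, and that the projection of this hull is always finely open. The first result was extended to arbitrary finely holomorphic maps in \cite{EEW10}. The converse problem, whether the whole hull of a curve arises from fine analytic continuation, was left open; see also \cite{EE08,Wie12}. For general pluripolar sets the answer is negative, since Edlund and El Marzguioui \cite{EE08} constructed nontrivial hulls without any fine analytic structure.

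The purpose of this paper is to prove the converse for all curves. Let $X$ be a connected complex manifold of dimension $n\ge2$, either compact or Stein. If $X$ is compact, let $\omega$ be any Hermitian form, not necessarily closed. If $X$ is Stein, let $\omega=\dc e^{\rho}$, where $\rho$ is a smooth strictly plurisubharmonic exhaustion. By a \emph{curve} we mean an irreducible one-dimensional analytic subset $A$ of an open subset of $X$. Its pluripolar hull is
\[
A^*=\bigcap\big\{\{u=-\infty\}:\ u\in\PSH(X,\omega),\ u|_A\equiv-\infty\big\}.
\]
This set does not depend on $\omega$. In the Stein case it is the classical hull, because $u$ is $\omega$-psh exactly when $u+e^\rho$ is psh.

A \emph{fine disc} is a nonconstant finely holomorphic map $F\colon U\to X$ defined on a fine domain $U\subset\C$; see Sect.~\ref{sect:fine}. We say that a fine disc $F'$ \emph{continues} $F$ if $F'^{-1}(F(U))$ is not polar. Fix a holomorphic embedding $F_0$ of the unit disc into $A$. A \emph{fine continuation} of $A$ is the last term of a finite chain $F_0,F_1,\dots,F_k$ of fine discs, each of which continues the preceding one. The choice of $F_0$ is irrelevant, since $A$ is irreducible. Let $\mathcal R(A)$ be the union of the images of all fine continuations of $A$.

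\begin{bigthm}\label{thmA}
Let $A$ be a curve in a compact or Stein manifold $X$. Then
\[
A^*=\mathcal R(A).
\]
Moreover, every fine disc $F$ for which $F^{-1}(A^*)$ is not polar is a fine continuation of $A$.
\end{bigthm}

There is no exceptional set in this statement: a fine disc contained in the hull passes through every point of the hull. For graphs we obtain the correct form of the conjecture of Levenberg, Martin and Poletsky, together with a bound on the number of sheets.

\begin{bigthm}\label{thmB}
Let $f$ be holomorphic on a domain $D\subset\C$, and let $\Gamma\subset\C^2$ be its graph.
\begin{enumerate}[label=(\roman*)]
\item $\Gamma$ fails to be complete pluripolar if and only if there is a finely holomorphic function on a fine domain $V\not\subset D$ which agrees with $f$ on a nonempty finely open subset of $V\cap D$.
\item For every $z_0\in\C$, the fibre $\Gamma^*\cap\{z=z_0\}$ is at most countable.
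\end{enumerate}
\end{bigthm}

The definition of the hull is not symmetric. For curves, the resulting relation nevertheless is.

\begin{bigthm}\label{thmC}
Let $A,A'$ be curves in a compact or Stein manifold. If $A^*$ contains a non-polar subset of the regular part of $A'$, then $A^*=A'^*$. In particular, $A'\subset A^*$ if and only if $A\subset A'^*$.
\end{bigthm}

Theorem~\ref{thmA} resembles the transcendental Nakamaye theorem of Collins--Tosatti \cite{CT15} and its extension to non-closed forms by Dang \cite{Dan24}. There, the common singular set of a family of currents with analytic singularities is identified with a union of subvarieties. The main tool is a gluing in the manner of Richberg: a local potential is attached to a global one by taking a maximum, and small multiples of functions with logarithmic poles are absorbed by strict positivity. Dang's point is that the reference form need not be closed for this. Following Dang, we allow non-closed forms, and we use a similar gluing to obtain a local maximum principle for an extremal function of $A$ on any compact Hermitian manifold (Lemmas~\ref{lem:gluing} and~\ref{lem:remove}).

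Here the singularities are arbitrary, so no Noetherian argument is available. Its place is taken by a finiteness theorem (Theorem~\ref{thm:finite}), proved by computing one Gram determinant in two ways. The closest earlier finiteness result that we know is due to Harvey, Lawson and Wermer \cite{HLW06}. It treats almost every fibre of the projective hull of a real analytic curve, by a different argument due to Bishop. To pass from finite fibres to holomorphic branches we adapt to the fine topology the subharmonicity method of Wermer, Aupetit and S\l odkowski for maximum modulus algebras; see \cite{AW98,Slo86}. The study of hulls through extremal functions goes back to Levenberg and Poletsky \cite{LP99}.

\medskip
Sect.~\ref{sect:prelim} collects the facts we need from fine potential theory and introduces narrow sets. Theorem~\ref{thmA} is proved in Sect.~\ref{sect:hull}, and Theorems~\ref{thmB} and~\ref{thmC} in Sect.~\ref{sect:appl}.

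\subsection*{Notation}
We write $\dc=i\partial\bar\partial$, $a_+=\max(a,0)$ and $\|f\|_E=\sup_E|f|$. The abbreviation usc stands for upper semicontinuous, and $v^*$ is the usc regularization of a function $v$. Points of $\C^n$ are written $x=(z,w)\in\C\times\C^{n-1}$. The letter $C$ denotes constants which may change from one occurrence to the next.

\section{Preliminaries}\label{sect:prelim}

A function $u\not\equiv-\infty$ is \emph{$\omega$-psh} if it is locally the sum of a psh function and a smooth one, and $\omega+\dc u\ge0$. This class is stable under maxima, convex combinations, and decreasing limits other than $-\infty$, whether or not $\omega$ is closed.

\subsection{Fine potential theory}\label{sect:fine}
The \emph{fine topology} of $\C$ is the coarsest one making all subharmonic functions continuous. A \emph{fine domain} is a nonempty finely open, finely connected set. Countable unions of polar sets are polar. We quote the following from \cite{Fug72}.

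\begin{proposition}\label{prop:fine}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The fine topology is locally connected. A finely open set has Lebesgue density one at each of its points. Hence it has countably many components, and it is not polar unless it is empty. Polar sets are finely closed and do not disconnect fine domains.
\item Any union of finely open sets differs from a countable subunion by a polar set.
\item Fine subharmonicity is a finely local property. It holds for restrictions of subharmonic functions and is preserved by finite maxima and uniform limits. A real function $v$ is finely harmonic if $v$ and $-v$ are finely subharmonic.
\item If $D\subset\C$ is open in the usual sense and $N$ is polar, then every bounded finely subharmonic function on $D\setminus N$ extends to a subharmonic function on $D$.
\end{enumerate}
\end{proposition}

A function $f$ on a finely open set is \emph{finely holomorphic} if $f$ and $zf$ are finely harmonic. This is one of the equivalent definitions in \cite{Fug81}. A map into $X$ is finely holomorphic if it is finely continuous and its local coordinates are finely holomorphic. Parts (a)--(c) below can be found in \cite{Fug81,Fug88}, and part (d) in \cite{EEW10}.

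\begin{proposition}\label{prop:holo}
Let $f$ be finely holomorphic on a fine domain $U$.
\begin{enumerate}[label=(\alph*)]
\item $f$ has fine complex derivatives of all orders, which are finely holomorphic. If $f$ and all its derivatives vanish at one point, then $f\equiv0$. Compositions of finely holomorphic functions, and holomorphic functions of finitely many of them, are finely holomorphic.
\item If $f$ is nonconstant, then it is finely open, its level sets and the zero set of $f'$ are countable, and it has a finely holomorphic local inverse wherever $f'\ne0$.
\item A bounded finely holomorphic function on $U\setminus N$, with $N$ polar, extends finely holomorphically to $U$.
\item If $F\colon U\to\Omega\subset\C^n$ is finely holomorphic and $u$ is psh on $\Omega$, then $F^{-1}\{u=-\infty\}$ is either polar or equal to $U$.
\end{enumerate}
\end{proposition}

By (b) and (d), the preimage of a polar set under a nonconstant finely holomorphic function is polar. By connectedness, (d) also holds for fine discs in $X$ and $\omega$-psh functions. Applying it along a chain gives the known inclusion
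\begin{equation}\label{eq:easy}
\mathcal R(A)\subset A^*.
\end{equation}

\begin{lemma}\label{lem:puiseux}
Let $p(z,T)$ be a monic polynomial in $T$ whose coefficients are finely holomorphic in a fine neighbourhood of $0$. There is an integer $e\ge1$ such that $p(\zeta^e,T)=\prod_j(T-r_j(\zeta))$, with all $r_j$ finely holomorphic in a fine neighbourhood of $0$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the ring of finely holomorphic germs at $0$. A germ which does not vanish at $0$ is a unit. A germ which vanishes at $0$ is divisible by $z$, by Proposition~\ref{prop:holo}(a),(c). By (a), only the zero germ is divisible by all powers of $z$. Thus $\mathcal O$ is a discrete valuation ring with residue field $\C$. It is Henselian, because a simple root of a polynomial is a holomorphic function of the coefficients.

Every finite extension of its fraction field is therefore totally and tamely ramified. Since units have roots of all orders, such an extension is generated by $\zeta=z^{1/e}$ for some $e$ \cite[II.7.7]{Neu99}, and its ring of integers is $\mathcal O[\zeta]$. Apply this to the splitting field of $p$. The elements of $\mathcal O[\zeta]$ are finely holomorphic germs in $\zeta$.
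\end{proof}

\subsection{Narrow sets}
The following notion expresses that holomorphic functions see a compact set as one-dimensional.

\begin{definition}
Let $E$ be a compact subset of an open set $\Omega\subset X$. The pair $(E,\Omega)$ has \emph{exponential decay} if there is $a>0$ such that, for all large $m$, the space $H^\infty(\Omega)$ of bounded holomorphic functions has a subspace $V_m$ of codimension at most $m$ on which
\[
\|f\|_E\le e^{-am}\|f\|_\Omega .
\]
A compact set $E\subset X$ is \emph{narrow} if $(E',\Omega)$ has exponential decay for every open set $\Omega$ and every compact set $E'\subset E\cap\Omega$.
\end{definition}

Exponential decay persists when $\Omega$ is enlarged, and under passage to compact subsets and finite unions of the sets $E$. A compact subset of an embedded holomorphic disc is narrow: cover it by small discs, require $f$ to vanish to high order at their centres, and apply the Schwarz lemma.

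\begin{lemma}\label{lem:narrow}
If $\Omega$ is a coordinate ball and $(E,\Omega)$ has exponential decay, then $E$ is narrow.
\end{lemma}

\begin{proof}
It suffices to treat the pairs $(E\cap\overline B(x,r/2),B(x,r))$ with $B(x,r)\subset\Omega$. Let $|f|\le1$ on $B(x,r)$, and let $T_df$ be its Taylor polynomial of degree $d\ge1$ at $x$. Then $|f-T_df|\le2^{-d}$ on $\overline B(x,r/2)$ and $\|T_df\|_\Omega\le C^d$, with $C>1$. Take $d=\lfloor am/(2\log C)\rfloor$. The condition $T_df\in V_m$ has codimension at most $m$, and it implies $|f|\le2^{-d}+e^{-am/2}$ on $E\cap\overline B(x,r/2)$.
\end{proof}

\section{Pluripolar hulls and fine discs}\label{sect:hull}

\subsection{Gluing and the maximum principle}
Fix an embedded open disc $A_0\subset A$, the image of $F_0$, and a closed subdisc $K\subset A_0$. For $t>0$, let $\mathcal F_t$ be the family of continuous $\omega$-psh functions $u\le0$ with $u\le-t$ on $K$. It contains the constant $-t$ and is stable under maxima. We set
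\[
h_t=-\sup\{u:u\in\mathcal F_t\}.
\]
This function is usc, and $0\le h_t\le t$.

\begin{lemma}\label{lem:extremal}
Each $h_t$ has compact support, and $A^*\subset\bigcup_{t\in\mathbb N}\{h_t>0\}$.
\end{lemma}

\begin{proof}
Suppose that $X$ is Stein and that $s=\rho(x)$ is large. Then $e^s(1+\rho-s)-e^\rho$ belongs to $\mathcal F_t$ and vanishes at $x$. This proves the first claim.

If $h_t(x)=0$ for all $t$, choose $u_j\in\mathcal F_{2^j}$ with $u_j(x)\ge-1$. The function $\sum_{j\ge1}2^{-j}u_j$ is $\omega$-psh and finite at $x$. It equals $-\infty$ on $K$, hence on $A$. So $x\notin A^*$.
\end{proof}

From now on we fix $t$ and write $h=h_t$.

\begin{definition}
A usc function $g\ge0$ on an open subset of $\C^n$ has \emph{property (M)} if $g+\phi$ has no local maximum, for any locally defined smooth strictly psh function $\phi$.
\end{definition}

This is $(n-1)$-plurisubharmonicity in the terminology of \cite{Slo86}. It only has to be checked at points where $g>0$, since a local maximum of $g+\phi$ at a zero of $g$ would be a local maximum of $\phi$. In particular, if $g$ has (M), so does $(g-\eta)_+$ for $\eta>0$.

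Suppose that $U$ is bounded and that $g$ is usc on $\overline U$ and has (M) in $U$. If $\phi$ is psh near $\overline U$, approximating it from above by smooth strictly psh functions gives
\begin{equation}\label{eq:max}
\max_{\overline U}(g+\phi)=\max_{\partial U}(g+\phi).
\end{equation}

\begin{lemma}[Gluing]\label{lem:gluing}
Let $\Omega$ be a chart in which $\omega\ge c\,\dc|x|^2$, with $c\ge0$, and let $y\in\Omega$. Then $(h-c|x-y|^2)_+$ has property (M) in $\Omega\setminus K$.
\end{lemma}

\begin{proof}
Otherwise there are a point $p\notin K$ with $h(p)>0$ and a smooth function $\psi$ near $p$, with $\omega+\dc\psi>0$, such that $h+\psi$ has a local maximum at $p$. We add a constant to $\psi$ and subtract a small multiple of $|x-p|^2$. We may then assume that $h(p)+\psi(p)=0$ and that $h+\psi\le-\e|x-p|^2$ near $p$.

Since $\psi(p)<0$, we can choose a small closed ball $\overline B$ centred at $p$ and disjoint from $K$, and $\delta>0$, such that
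\[
\psi+\delta<0\ \text{ on }\overline B,\qquad \psi+\delta<-h\ \text{ on }\partial B .
\]
By compactness, some $u\in\mathcal F_t$ satisfies $u>\psi+\delta$ on $\partial B$. The function
\[
\widetilde u=\begin{cases}\max(u,\psi+\delta)&\text{on }B,\\ u&\text{on }X\setminus B\end{cases}
\]
belongs to $\mathcal F_t$. But $\widetilde u(p)\ge-h(p)+\delta$, which contradicts the definition of $h$.
\end{proof}

A small multiple of a function with logarithmic poles along $A_0$ allows us to remove the restriction $p\notin K$.

\begin{lemma}\label{lem:remove}
Every $y\in X$ is the origin of a chart $\Omega$ on which there are a constant $c>0$ and a function $g$ with property (M) such that
\[
g\le(h-c|x|^2)_+\ \text{ on }\Omega,\qquad g=(h-c|x|^2)_+\ \text{ on }\Omega\setminus A_0 .
\]
\end{lemma}

\begin{proof}
Put $g_0=(h-c|x|^2)_+$, with $c>0$ as in Lemma~\ref{lem:gluing}. If $y\notin K$, take $\Omega$ disjoint from $K$ and $g=g_0$.

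If $y\in K$, choose the chart so that $A_0\cap\Omega=\{w=0\}$ and $|w|\le1$. Let $g$ be the usc regularization of $g_0|_{\Omega\setminus A_0}$. Let $U\Subset\Omega$ be a ball and let $\phi$ be smooth and psh near $\overline U$. Applying \eqref{eq:max} to $g_0$ on $U\setminus A_0$ gives
\[
g+\phi+\e\log|w|\le\max_{\partial U}(g+\phi)\quad\text{on }U\setminus A_0 .
\]
Let $\e\to0$ and regularize. Then $g+\phi\le\max_{\partial U}(g+\phi)$ on $U$. This implies (M), because a local maximum can be made strict by a small perturbation of a strictly psh $\phi$.
\end{proof}

\subsection{A finiteness theorem}
We first use the strict positivity of $\omega$ to propagate narrowness away from $K$.

\begin{proposition}\label{prop:narrow}
For every $\tau>0$, the set $E_\tau=\{h\ge\tau\}\cup K$ is narrow.
\end{proposition}

\begin{proof}
Cover the support of $h$ by finitely many coordinate balls $B(x_i,r)$ such that $\omega\ge c\,\dc|x|^2$ on the coordinate balls $B(x_i,3r)$, with a fixed $c>0$. For $\tau>t$ we have $E_\tau=K$, which is narrow. So it suffices to show that if $E_\tau$ is narrow, then so is $E_{\tau'}$ for every $\tau'>(\tau-cr^2)_+$.

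Let $f$ be holomorphic on $B(x_i,3r)$ with $|f|\le1$. Suppose that $|f|\le e^{-m}$ on $E_\tau\cap\overline B(x_i,2r)$, where $m>0$. For $y\in\overline B(x_i,r)$ consider
\[
(h-c|x-y|^2)_++\frac tm\log|f|\quad\text{on }\overline B(y,r).
\]
This function is at most $0$ on $E_\tau$, and at most $(\tau-cr^2)_+$ on the rest of the boundary sphere. By Lemma~\ref{lem:gluing} and \eqref{eq:max}, applied on $B(y,r)\setminus K$,
\[
h(y)+\frac tm\log|f(y)|\le(\tau-cr^2)_+ .
\]
Hence $|f|\le e^{-\theta m}$ on $\{h\ge\tau'\}\cap\overline B(x_i,r)$, where $\theta=(\tau'-(\tau-cr^2)_+)/t>0$. This set therefore has exponential decay in $B(x_i,3r)$, and Lemma~\ref{lem:narrow} concludes the proof.
\end{proof}

The next result is the main estimate of the paper. It is a substitute for Jensen's formula on a set which is not yet known to carry any analytic structure.

\begin{theorem}\label{thm:finite}
Let $\B'\Subset\B$ be balls in $\C^n$. Let $E\subset\B'$ be a narrow compact set, and let $Z\subset\B'\setminus E$ be nonempty. Suppose that, for some $\theta\in(0,1]$,
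\begin{equation}\label{eq:two}
|f(x)|\le\|f\|_E^{\theta}\,\|f\|_{\B'}^{1-\theta}\qquad(x\in Z,\ f\in\mathcal O(\B)).
\end{equation}
Then there are $b>0$ and finite sets $Y_j\subset E$, with $m_j=\#Y_j\to\infty$, such that every $\ell\in\mathcal O(\B)$ with $|\ell|\le1$ satisfies
\begin{equation}\label{eq:jensen}
b\cdot\#\big(Z\cap\{\ell=0\}\big)\le\liminf_{j\to\infty}\frac1{m_j}\sum_{y\in Y_j}\log\frac1{|\ell(y)|}.
\end{equation}
\end{theorem}

\begin{proof}
The set $E$ is infinite. Otherwise a polynomial vanishing on $E$ but not at a point of $Z$ would violate \eqref{eq:two}.

Let $H$ be the Hilbert space of square-integrable holomorphic functions on $\B$, and let $e_y\in H^*$ be evaluation at $y$. For a finite set $Y\subset\B$, let $H_Y\subset H$ consist of the functions vanishing on $Y$. Let $\Delta(Y)>0$ be the square root of the Gram determinant of $(e_y)_{y\in Y}$. Define $\Delta(Y|S)$ in the same way, using the restrictions of the $e_y$ to $H_S$. For disjoint finite sets $S$ and $Y$, the base times height formula gives
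\begin{equation}\label{eq:sym}
\Delta(S)\,\Delta(Y|S)=\Delta(S\cup Y)=\Delta(Y)\,\Delta(S|Y).
\end{equation}

\smallskip
\textbf{Step 1:} \emph{Choice of the sets $Y_j$.}
Let $D_m$ be the maximum of $\Delta(Y)$ over subsets $Y\subset E$ with $m$ points. The number $\Delta(Y)$ is the product of the $m$ singular values of the evaluation map $H\to\C^m$. This map has norm at most $C\sqrt m$. Since $E$ is narrow, there is $a>0$ such that its norm is at most $C\sqrt m\,e^{-a\lfloor m/2\rfloor}$ on a subspace of codimension at most $m/2$. Consequently $D_m\le e^{-am^2/5}$ for large $m$.

It follows that $D_{m+1}/D_m\le e^{-am/5}$ for infinitely many $m$, since otherwise $D_m\ge C^{-1}e^{-am^2/10}$. Let $m_j$ run through these values and let $Y_j$ realize $D_{m_j}$. For $y\in E\setminus Y_j$,
\[
\big\|e_y|_{H_{Y_j}}\big\|=\frac{\Delta(Y_j\cup\{y\})}{\Delta(Y_j)}\le e^{-am_j/5}.
\]
Put $b=\theta a/5$. By \eqref{eq:two},
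\begin{equation}\label{eq:small}
\big\|e_x|_{H_{Y_j}}\big\|\le Ce^{-bm_j}\qquad(x\in Z).
\end{equation}

\smallskip
\textbf{Step 2:} \emph{Exchanging the two sets.}
Let $S$ consist of $k$ points of $Z\cap\{\ell=0\}$, and write $Y=Y_j=\{y_1,\dots,y_m\}$. We have
\[
\Delta(Y|S)=\sup\big\{|\det(f_p(y_q))|:\ f_1,\dots,f_m\in H_S,\ \|f_p\|\le1\big\},
\]
and the same formula holds for $\Delta(Y)$ with $H$ in place of $H_S$. Multiplication by $\ell$ maps the unit ball of $H$ into that of $H_S$. Hence
\[
\Delta(Y|S)\ge\Delta(Y)\prod_{y\in Y}|\ell(y)|.
\]
Combining this with \eqref{eq:sym}, Hadamard's inequality and \eqref{eq:small}, we get
\[
\Delta(S)\prod_{y\in Y_j}|\ell(y)|\le\Delta(S|Y_j)\le C^ke^{-bkm_j}.
\]
Take logarithms, divide by $m_j$, and let $j\to\infty$ with $S$ fixed. This gives \eqref{eq:jensen}.
\end{proof}

\begin{definition}
Let $D\subset\C$ be a disc and $B\subset\C^{n-1}$ a ball. A usc function $g\ge0$ on $\overline D\times\overline B$ is \emph{admissible} if
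\begin{enumerate}[label=(\roman*)]
\item it has (M) in $D\times B$ and vanishes on $\overline D\times\partial B$;
\item for each $\tau>0$, the number of points $w$ with $g(z,w)\ge\tau$ is locally bounded for $z\in D$.
\end{enumerate}
\end{definition}

If $g$ is admissible and $g\le\eta$ on $\overline{D'}\times\partial B'$, where $D'\times B'\Subset D\times B$, then $(g-\eta)_+$ is admissible on $\overline{D'}\times\overline{B'}$.

\begin{proposition}\label{prop:tube}
Let $g$ be as in Lemma~\ref{lem:remove} and let $\eta>0$. After a unitary change of coordinates, $(g-\eta)_+$ is admissible on some product $\overline D\times\overline B$ centred at the origin.
\end{proposition}

\begin{proof}
Fix balls $\B'\Subset\B\Subset\Omega$ centred at the origin, and an open set $U\Subset\B'$. For $\tau>0$, and $g'$ equal to $g$ or $(g-\eta)_+$, put
\[
E=\partial U\cap\{g'\ge\tau/2\},\qquad Z=U\cap\{g'\ge\tau\}.
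\]
The set $E$ is narrow by Proposition~\ref{prop:narrow}. If $\|f\|_{\B'}=1$ and $\|f\|_E\le e^{-m}$, then $g'+\frac tm\log|f|\le\tau/2$ on $\partial U$, hence on $U$. So \eqref{eq:two} holds with $\theta=\tau/(2t)$, and Theorem~\ref{thm:finite} applies whenever $Z\ne\varnothing$. We use it twice.

First let $U$ be a ball centred at the origin, with $g'=g$ and $\tau=\eta$. Consider the linear forms $\ell_v(x)=\langle x,v\rangle/R$, where $|v|=1$ and $R$ is the radius of $\B$. The average of $\log(1/|\ell_v(y)|)$ over $v$ is finite and does not depend on $y\in\partial U$. By Fatou's lemma, the right-hand side of \eqref{eq:jensen} is finite for some $v$. We choose unitary coordinates in which $\{\ell_v=0\}=\{z=0\}$. Then $\{g\ge\eta\}\cap\{z=0\}$ is finite near the origin. So $g<\eta$ on $\{0\}\times\partial B$ for a small ball $B$, and by semicontinuity on $\overline D\times\partial B$ for a small disc $D$. This proves (i).

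Next let $U=D\times B$ and $g'=(g-\eta)_+$, with $\tau$ arbitrary. Now $E\subset\partial D\times\overline B$. Applying \eqref{eq:jensen} to $\ell=(z-z_1)/(2R)$ bounds the number of points of $Z$ over $z_1\in D$ by $b^{-1}\log(2R/\operatorname{dist}(z_1,\partial D))$. This proves (ii).
\end{proof}

\subsection{Fine analytic structure}
In this subsection $g$ is an arbitrary admissible function on $\overline D\times\overline B$.

\begin{lemma}\label{lem:fibre}
If $\phi$ is psh on $D\times(\C^{n-1})^k$, then
\[
z\longmapsto\max_{w_1,\dots,w_k\in\overline B}\Big(\sum_{i=1}^kg(z,w_i)+\phi(z,w_1,\dots,w_k)\Big)
\]
is subharmonic on $D$, or identically $-\infty$.
\end{lemma}

\begin{proof}
The function is usc. Let $k=1$. By decreasing approximation on a smaller disc, we may assume that $\phi$ is smooth and strictly psh. Let $D'\Subset D$ be a disc and $p$ a harmonic polynomial. Suppose that $g+\phi-p(z)$ attains its maximum over $\overline{D'}\times\overline B$ at a point $(z_0,w_0)$ with $z_0\in D'$. Property (M) forces $w_0\in\partial B$. But then $g(\cdot,w_0)\equiv0$, and the strictly subharmonic function $\phi(\cdot,w_0)-p$ has an interior maximum. This is impossible, and the case $k=1$ follows.

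For $k>1$, the function $\max_{w_k}(g(z,w_k)+\phi)$ is psh in the remaining variables, or identically $-\infty$. Indeed, it is usc. On a complex line parametrized by $z$ we can apply the case $k=1$. On a line where $z$ is constant it is a supremum of subharmonic functions. We conclude by induction.
\end{proof}

Let $\sigma_k(z)$ be the sum of the $k$ largest values of $g(z,\cdot)$, taken at distinct points, and put $\sigma_0=0$. By the lemma, $\sigma_1$ is subharmonic. Now apply the lemma with
\[
\phi=\e\sum_{i<j}\log\frac{|w_i-w_j|}{\operatorname{diam}B}
\]
and let $\e\searrow0$. We see that $\sigma_k$ is the limit of a bounded increasing sequence of subharmonic functions. By Cartan's theorem,
\begin{equation}\label{eq:cartan}
\sigma_k^*\text{ is subharmonic, and }\sigma_k^*=\sigma_k\text{ outside a polar set.}
\end{equation}

A \emph{branch} is a finely holomorphic map $G\colon U\to B$, defined on a fine domain $U\subset D$, such that $g(z,G(z))$ is positive and finely continuous. We identify it with the fine disc $z\mapsto(z,G(z))$.

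\begin{theorem}\label{thm:structure}
There is a polar set $N\subset D$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $z_1\in D\setminus N$ and $\tau>0$, there are a fine domain $U\ni z_1$ and finitely many branches $G_i$ on $U$ whose graphs are disjoint and cover $\{g\ge\tau\}\cap(U\times\overline B)$. Each function $g(z,G_i(z))$ is finely subharmonic.
\item Two branches which agree at a point of $D\setminus N$ agree on a fine neighbourhood of that point.
\item Every point of $D\times B$ at which $g>0$ lies on a fine disc $F$ in $D\times B$ such that $\{g\circ F>0\}$ is not polar.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the countably many triples $(D',B',\eta)$ with rational data such that $\eta>0$, $D'\times B'\Subset D\times B$, and $g\le\eta$ on $\overline{D'}\times\partial B'$. For each of them, $(g-\eta)_+$ is admissible on $\overline{D'}\times\overline{B'}$. Let $N$ be the union of the exceptional sets in \eqref{eq:cartan} for all these functions.

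\smallskip
\textbf{Step 1:} \emph{Isolating the sheets.}
Let $z_1\notin N$, and let $w_1,\dots,w_k$ be the points with $g(z_1,w_i)\ge\tau$. Fix a rational $\eta\in(0,\tau/4)$. Choose rational balls $B_i\Subset B$ containing $w_i$, with disjoint closures, such that $g(z_1,\cdot)<\eta$ on $\overline{B_i}\setminus\{w_i\}$. By semicontinuity there is a rational disc $D'\ni z_1$ with
\[
g<\eta\ \text{ on }\overline{D'}\times\partial B_i,\qquad g<\tau\ \text{ on }\overline{D'}\times\Big(\overline B\setminus\bigcup_iB_i\Big).
\]

Fix $i$, and let $\sigma_1,\sigma_2$ refer to $(g-\eta)_+$ on $\overline{D'}\times\overline{B_i}$. Since $z_1\notin N$, we have $\sigma_2^*(z_1)=\sigma_1(z_1)>3\eta$. Thus
\[
U_i=\{\sigma_1>3\eta\}\cap\{\sigma_2^*-\sigma_1<\eta\}
\]
is a finely open set containing $z_1$. For $z\in U_i$ there is exactly one point $G(z)\in B_i$ with $g(z,G(z))>4\eta$, and $g(z,\cdot)<2\eta$ at all other points of $\overline{B_i}$. Moreover $g(z,G(z))=\sigma_1(z)+\eta$.

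\smallskip
\textbf{Step 2:} \emph{The map $G$ is finely holomorphic.}
Let $\phi$ be the real part of a holomorphic polynomial in $(z,w)$. If its oscillation on $\overline{D'}\times\overline{B_i}$ is less than $2\eta$, then
\[
\max_{w\in\overline{B_i}}\big((g-\eta)_++\phi\big)(z,w)=\sigma_1(z)+\phi(z,G(z))\qquad(z\in U_i).
\]
The left-hand side is subharmonic by Lemma~\ref{lem:fibre}. Taking small linear functions $\phi$ shows that $G$ is finely continuous.

Now let $\phi$ be arbitrary and fix $z_2\in U_i$. Choose a product $D''\times B''\Subset D'\times B_i$, centred at $(z_2,G(z_2))$, on whose closure $\phi$ oscillates by less than $2\eta$. After shrinking $D''$ we have $g<2\eta$ on $\overline{D''}\times\partial B''$. For $z$ in a fine neighbourhood of $z_2$ we have $G(z)\in B''$, and then
\[
\max_{w\in\overline{B''}}\big((g-2\eta)_++\phi\big)(z,w)=\sigma_1(z)-\eta+\phi(z,G(z)).
\]
Therefore $\sigma_1+\phi(z,G(z))$ is finely subharmonic on $U_i$ for every such $\phi$. Replace $\phi$ by $\pm j\phi$, divide by $j$, and let $j\to\infty$. It follows that $\phi(z,G(z))$ is finely harmonic. In particular $G$ and $zG$ are finely harmonic, so $G$ is finely holomorphic.

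This proves (i), with $U$ the fine component of $D'\cap\bigcap_iU_i$ containing $z_1$.

For (ii), let $G$ be a branch defined at $z_1\notin N$, and apply (i) with $\tau<g(z_1,G(z_1))$. Finely near $z_1$, the graph of $G$ lies in the union of the graphs of the $G_i$. By fine continuity, $G$ coincides there with the unique $G_i$ such that $G_i(z_1)=G(z_1)$.

\smallskip
\textbf{Step 3:} \emph{Arbitrary points.}
Let $g(z_0,w_0)>0$. We shrink $D\times B$ around this point and replace $g$ by $(g-\eta)_+$ for a suitable $\eta<g(z_0,w_0)$. We may thus assume that $w_0$ is the only point where $g(z_0,\cdot)>0$. Let $N$ be a polar set for this new function which satisfies (i) and contains the exceptional sets in \eqref{eq:cartan}.

The functions $\gamma_j=\sigma_j^*-\sigma_{j-1}^*$ are finely continuous. Outside $N$, $\gamma_j(z)$ is the $j$-th largest value of $g(z,\cdot)$. We have $\gamma_1(z_0)=g(z_0,w_0)>0$. By admissibility and fine continuity, $\gamma_j(z_0)\ge0$ and $\gamma_j(z_0)\to0$ as $j\to\infty$. So there are $k$ and $\theta>0$ such that the finely open set
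\[
V=\{\gamma_k>\theta>\gamma_{k+1}\}
\]
contains $z_0$. Over each $z\in V\setminus N$ there are exactly $k$ points with $g\ge\theta$. By (i), they are given finely locally by $k$ branches $G_1,\dots,G_k$. By semicontinuity they tend to $w_0$ as $z\to z_0$.

For $1\le\nu\le n-1$, let $G_{j,\nu}$ be the $\nu$-th component of $G_j$ and put
\[
p_\nu(z,T)=\prod_{j=1}^k(T-G_{j,\nu}(z)).
\]
The coefficients are well defined, bounded and finely holomorphic on $V\setminus N$. They extend to $V$, and $p_\nu(z_0,T)=(T-w_{0,\nu})^k$. By Lemma~\ref{lem:puiseux}, for a common integer $e$,
\[
p_\nu(z_0+\zeta^e,T)=\prod_{j=1}^k(T-r_{\nu j}(\zeta))
\]
on a small fine domain $W\ni0$. The finitely many fine discs
\[
\zeta\longmapsto\big(z_0+\zeta^e,\ r_{1j_1}(\zeta),\dots,r_{n-1,j_{n-1}}(\zeta)\big)
\]
all pass through $(z_0,w_0)$, and they lie in $D\times B$ if $W$ is small. For each $\zeta\in W$ outside a polar set, one of them takes a value at which $g\ge\theta$. Hence one of them does so on a non-polar set. This proves (iii).
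\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
Call a fine disc \emph{good} if it is a fine continuation of $A$, and \emph{bad} otherwise. A fine disc which continues a good one is good. In particular, $F^{-1}(A_0)$ is polar for every bad $F$.

\begin{proposition}\label{prop:good}
If $F$ is a bad fine disc, then $\{h\circ F>0\}$ is polar.
\end{proposition}

\begin{proof}
Suppose not. Then
\[
\mu=\sup\big\{\tau:\ \{h\circ F\ge\tau\}\text{ is not polar for some bad }F\big\}
\]
lies in $(0,t]$. The support of $h$ is compact. So there are a point $y\in X$, bad discs $F_j$, and non-polar sets $P_j$ such that
\[
F_j(P_j)\to\{y\},\qquad\liminf_j\ \inf_{P_j}h\circ F_j\ge\mu .
\]
After removing polar sets we may assume that $F_j(P_j)\cap A_0=\varnothing$.

Fix $\eta\in(0,\mu)$. Lemma~\ref{lem:remove} and Proposition~\ref{prop:tube} give coordinates centred at $y$ and an admissible function $g$ on $\overline D\times\overline B$ such that
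\begin{equation}\label{eq:g}
g\le(h-c|x|^2-\eta)_+,\quad\text{with equality outside }A_0 .
\end{equation}
Let $N$ be given by Theorem~\ref{thm:structure}. A point $(z,w)$ with $z\notin N$ and $g(z,w)>0$ lies on a branch. By part (ii), any two branches through it continue each other, so they are both good or both bad. We call the point good or bad accordingly, and set
\[
s(z)=\sup\big(\{0\}\cup\{g(z,w):(z,w)\text{ is bad}\}\big),\qquad z\in D\setminus N .
\]

\smallskip
\textbf{Step 1:} \emph{The function $s$ is subharmonic.}
In the situation of Theorem~\ref{thm:structure}(i), we have on $U\setminus N$
\[
\max(s,\tau)=\max\big(\{\tau\}\cup\{g(z,G_i(z)):G_i\text{ is bad}\}\big).
\]
So $\max(s,\tau)$ is finely subharmonic on $D\setminus N$ for every $\tau>0$, and so is its uniform limit $s$. By Proposition~\ref{prop:fine}(d), $s$ extends to a subharmonic function on $D$.

\smallskip
\textbf{Step 2:} \emph{An upper bound.}
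Let $G$ be a bad branch. By \eqref{eq:g},
\[
h(z,G(z))\ge g(z,G(z))+c|z|^2+\eta .
\]
The right-hand side is finely continuous, and nonempty finely open sets are not polar. By the definition of $\mu$, it is therefore at most $\mu$ everywhere. Thus
\begin{equation}\label{eq:upper}
s(z)\le(\mu-\eta-c|z|^2)_+\qquad(z\in D\setminus N).
\end{equation}

\smallskip
\textbf{Step 3:} \emph{A lower bound.}
Put $\tau=(\mu-\eta)/2$. By Theorem~\ref{thm:structure}(i) and Proposition~\ref{prop:fine}(b), there is a polar set $N'\supset N$ such that countably many branches cover the part of $\{g\ge\tau\}$ lying over $D\setminus N'$. By \eqref{eq:g}, $\liminf_j\inf_{P_j}g\circ F_j\ge\mu-\eta$. In particular $g\circ F_j\ge\tau$ on $P_j$ for large $j$.

For such $j$, choose a fine component $U_j$ of $F_j^{-1}(D\times B)$ which meets $P_j$ in a non-polar set. The function $z\circ F_j$ is nonconstant on $U_j$. Otherwise $F_j(P_j\cap U_j)$ would be finite by admissibility, and $F_j$ would be constant on a non-polar set, hence constant. So the preimage of $N'$ under $z\circ F_j$ is polar in $U_j$.

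Consequently $F_j$ maps a non-polar subset of $P_j$ into a single branch, and over $D\setminus N'$. This branch is bad, because $F_j$ continues it. We obtain points $z_j\in D\setminus N$ with $z_j\to0$ and $\liminf s(z_j)\ge\mu-\eta$. By semicontinuity, $s(0)\ge\mu-\eta>0$. Together with \eqref{eq:upper}, this contradicts the sub-mean value inequality on small discs centred at $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $F$ be a fine disc such that $F^{-1}(A^*)$ is not polar. By Lemma~\ref{lem:extremal}, $\{h_t\circ F>0\}$ is not polar for some $t$. By Proposition~\ref{prop:good}, $F$ is good. This is the second assertion.

In view of \eqref{eq:easy}, it remains to show that every $y\in A^*\setminus A_0$ belongs to $\mathcal R(A)$. Choose $t$ with $h_t(y)>0$. Apply Lemma~\ref{lem:remove} and Proposition~\ref{prop:tube} at $y$, with $\eta<h_t(y)$. We get an admissible function $g\le h_t$ with $g(y)>0$. Theorem~\ref{thm:structure}(iii) provides a fine disc $F$ through $y$ such that $\{h_t\circ F>0\}$ is not polar. This disc is good by Proposition~\ref{prop:good}, so $y\in\mathcal R(A)$.
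\end{proof}

\section{Graphs and the symmetry of hulls}\label{sect:appl}

\subsection{Graphs of holomorphic functions}
Part (ii) of Theorem~\ref{thmB} is the case $\ell=z-z_0$ of the following statement.

\begin{proposition}\label{prop:countable}
Let $A$ be a curve in $\C^n$ and let $\ell$ be an entire function which does not vanish identically on $A$. Then $A^*\cap\{\ell=0\}$ is at most countable.
\end{proposition}

\begin{proof}
Choose $K$ so that $\ell$ has no zero on it. Fix $t\ge\tau>0$ and a ball $U$ containing $K$ and the support of $h_t$. Let $U\Subset\B'\Subset\B$ be larger balls. By Lemma~\ref{lem:gluing} with $c=0$, the function $h_t$ has (M) in $U\setminus K$.

If $\|f\|_{\B'}=1$ and $\|f\|_K\le e^{-m}$, then \eqref{eq:max} gives $h_t+\frac tm\log|f|\le0$ on $U$. So \eqref{eq:two} holds with $E=K$, $Z=\{h_t\ge\tau\}\setminus K$ and $\theta=\tau/t$. Applying Theorem~\ref{thm:finite} to $\ell/\|\ell\|_{\B}$ shows that $\{h_t\ge\tau\}\cap\{\ell=0\}$ is finite. Lemma~\ref{lem:extremal} completes the proof.
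\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}(i)]
If a function as in the statement exists, its graph is a fine continuation of $\Gamma$ which is not contained in $\Gamma$. Hence $\Gamma^*\ne\Gamma$, and $\Gamma$ is not complete pluripolar.

For the converse we use Zeriahi's theorem \cite{Zer89}: a pluripolar subset of $\C^n$ which is both $F_\sigma$ and $G_\delta$, and equals its hull, is complete pluripolar. So if $\Gamma$ is not complete pluripolar, then $\Gamma^*\ne\Gamma$. By Theorem~\ref{thmA}, some chain of fine discs leaves $\Gamma$. Let $F=(\alpha,\beta)\colon U\to\C^2$ be its first term not contained in $\Gamma$. Then $F^{-1}(\Gamma)$ is not polar, and therefore $\alpha$ is nonconstant.

On some fine component $U_0$ of $\alpha^{-1}(D)$, the function $\beta-f\circ\alpha$ vanishes on a non-polar set, hence identically. Since $U_0\ne U$, the fine boundary $P$ of $U_0$ in $U$ is nonempty, and $\alpha(P)\cap D=\varnothing$.

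Suppose that $\alpha'(\zeta_0)\ne0$ for some $\zeta_0\in P$. Then $\beta\circ\alpha^{-1}$, defined on a small fine domain containing $\alpha(\zeta_0)$, is the required function.

Otherwise $P$ is countable. Then $U\setminus P$ is a fine domain, so $U=U_0\cup P$. Choose a fine domain $W\subset U$ which meets $P$ and on which $\beta$ is bounded. The fine domain $V=\alpha(W)$ is not contained in $D$. The set $V\setminus D$ is countable, and $f$ is bounded on $V\cap D=\alpha(W\cap U_0)$. By Proposition~\ref{prop:holo}(c), $f|_{V\cap D}$ extends finely holomorphically to $V$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

\begin{lemma}\label{lem:symmetric}
If a fine disc $F'\colon U'\to X$ continues $F\colon U\to X$, then $F$ continues $F'$.
\end{lemma}

\begin{proof}
A finely holomorphic function is approximately differentiable at every point, by Propositions~\ref{prop:fine}(a) and~\ref{prop:holo}(a). Its domain is therefore a countable union of sets on which it is Lipschitz \cite[3.1.8]{Fed69}. A Lipschitz map increases logarithmic capacity by at most a constant factor. Hence finely holomorphic functions map polar sets to polar sets.

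Put $P=F^{-1}(F'(U'))$ and $P'=F'^{-1}(F(U))$, so that $F(P)=F'(P')$. Suppose that $P$ is polar and $P'$ is not. Choose a chart $\Omega$ and a fine component $W$ of $F'^{-1}(\Omega)$ such that $P'\cap W$ is not polar. Let $z$ be a coordinate for which $z\circ F'$ is nonconstant on $W$. The set $z(F(P)\cap\Omega)$ is polar, so its preimage in $W$ under $z\circ F'$ is polar. But this preimage contains $P'\cap W$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By hypothesis there is an embedded holomorphic disc $F_0'$ in $A'$ such that $F_0'^{-1}(A^*)$ is not polar. By Theorem~\ref{thmA}, a chain of fine discs joins $F_0$ to $F_0'$. By Lemma~\ref{lem:symmetric}, this chain can be reversed. So $A$ and $A'$ have the same fine continuations, and Theorem~\ref{thmA} gives $A^*=A'^*$.
\end{proof}

The assumption $\dim A=1$ enters through the exponential decay in Step~1 of Theorem~\ref{thm:finite}. We do not know a corresponding description of the hull when $\dim A\ge2$.

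\end{document}
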